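\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\title[Dynamical degrees of subvarieties]{Dynamical degrees of subvarieties under rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dynamical degrees, Generic orbits, Heights of subvarieties, Lyapunov multipliers, Rational maps, Siu's inequality}
\subjclass[2020]{37F80, 14E05, 14C17, 37P55}

\begin{document}
\begin{abstract}
The dynamical degrees $\lambda_p(f)$ of a rational map $f$ describe the iterates of a generic linear section. We define them for any subvariety $V$ with generic orbit, in any characteristic. The defining limits exist and are birational invariants, and their successive ratios form a subsequence of the ratios $\lambda_p(f)/\lambda_{p-1}(f)$. We also determine, up to a polynomial factor, the growth of the pullbacks of a product of nef divisors. The main tool is an interlacing property deduced from Siu's inequality on linear sections. There are applications to Zariski dense orbits and to heights of subvarieties. An example in positive characteristic shows that genericity cannot be weakened to Zariski density.
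\end{abstract}
\maketitle

\section{Introduction}

Dynamical degrees are the basic numerical invariants of a dominant rational selfmap. Let $X\subset\mathbb P^M$ be a projective variety of dimension $k$ with hyperplane class $L$, and let $f:X\dashrightarrow X$ be dominant. For $0\le p\le k$ one puts
\begin{equation}\label{eq:lambda}
\lambda_p(f)=\lim_{n\to\infty}\big(\deg (f^n)^*(L^p)\big)^{1/n}.
\end{equation}
Over $\mathbb C$ the existence of this limit is due to Russakovskii and Shiffman \cite{RS} and to Dinh and Sibony \cite{DS}. Truong \cite[Theorem 1.1]{T1} proved algebraically, in characteristic zero, that the limit exists, is a birational invariant, is log-concave in $p$, and can be computed with norms on the numerical groups $N^p_{\mathbb R}(X)$. The restriction on the characteristic was removed in \cite{T2,Dang}. By log-concavity the numbers $\mu_i=\lambda_i(f)/\lambda_{i-1}(f)$ satisfy
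\[
\mu_1\ge\mu_2\ge\dots\ge\mu_k>0.
\]
They are the cohomological Lyapunov multipliers of Xie \cite{Xie}, and we call them the \emph{multipliers} of $f$.

Recently Hu \cite{Hu}, extending work of Dang and Favre \cite{DF}, has shown that $\deg(f^n)^*(L^p)$ equals $\lambda_p(f)^n$ up to a polynomial factor, and has found its exact asymptotics when $\mu_p>\mu_{p+1}$.

These results describe a generic linear section. If we follow a given subvariety instead, or a nef class which is not big, the degrees are no longer submultiplicative, and it is not clear that they have a growth rate. For morphisms this follows from linear algebra. For rational maps, Xie \cite{Xie} found recursive inequalities which control curves and heights of points. Matsuzawa \cite{Mat} used them to prove that a point with generic orbit has an arithmetic degree; see also \cite{SXY,HS}. Here we treat subvarieties of every dimension.

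Varieties are integral throughout. Let $V\subset X$ be a subvariety of dimension $q$. We always assume that its orbit is well defined: $V_0=V$, the map $f$ is defined at the generic point of $V_n$, and $V_{n+1}=\overline{f(V_n)}$ has dimension $q$. The orbit is \emph{generic} if each proper closed subset of $X$ contains $V_n$ for only finitely many $n$. With $\pi_1,\pi_2$ the projections from the graph of $f^n|_V$, put
\[
\deg_p(f^n,V)=\pi_2^*L^p\cdot\pi_1^*L^{q-p},\qquad 0\le p\le q.
\]
In particular $\deg_q(f^n,V)$ is the degree of the cycle $f^n_*V=\deg(f^n|_V)\,V_n$. Our first main result is the following.

\begin{theorem}\label{main}
Let $K$ be an algebraically closed field of any characteristic, $X$ a projective variety over $K$, and $f:X\dashrightarrow X$ a dominant rational map. Let $V\subset X$ be a subvariety of dimension $q$ with generic orbit.

1. For $0\le p\le q$ the following limit exists:
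\[
\lambda_p(f,V)=\lim_{n\to\infty}\deg_p(f^n,V)^{1/n}.
\]

2. These numbers do not change when $V$ is replaced by some $V_n$, and they are birational invariants.

3. There are indices $1\le i_1<\dots<i_q\le k$ such that
\[
\lambda_p(f,V)=\mu_{i_1}\cdots\mu_{i_p}\qquad\text{for all }0\le p\le q.
\]
In particular $\lambda_p(f,V)$ is log-concave in $p$, and takes only finitely many values as $V$ varies.

4. If $X$ is smooth, then $\lambda_q(f,V)=\lim_n\|f^n_*V\|^{1/n}$ for every norm on $N^{k-q}_{\mathbb R}(X)$.
\end{theorem}

The case $V=X$ is the existence, invariance and log-concavity of (\ref{eq:lambda}). The case $q=1$ is the geometric counterpart of Matsuzawa's theorem. To our knowledge the result is new for $1<q<k$. Part 3 says that $V$ grows like a $q$-dimensional linear subspace in Oseledets' multiplicative ergodic theorem. The proof also gives a uniform statement, which applies to periodic subvarieties as well.

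\begin{theorem}\label{uniform}
For every $\varepsilon>0$ there is a proper closed subset $Z\subset X$ with the following property. If $V_n\not\subset Z$ for all large $n$, then there are $i_1<\dots<i_q$ such that, for each $p\le q$, all limit points of $\deg_p(f^n,V)^{1/n}$ lie within a factor $1+\varepsilon$ of $\mu_{i_1}\cdots\mu_{i_p}$.
\end{theorem}

Let us outline the proof. Xie's inequalities say that certain combinations of three pullbacks of $L$ are big. We show that on a generic linear section of codimension $r$ stronger inequalities hold, in which $r$ multipliers are skipped. Each time interval gives $q$ ratios of consecutive degrees of $V$, which behave like singular values. The stronger inequalities produce $q$ multipliers with distinct indices which separate the ratios on one interval from those on the next. These multipliers can only increase with time, so they stabilize.

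\begin{remarks}
1) Every set of indices occurs. Over $\mathbb C$ take $f=(x_1^{a_1},\dots,x_k^{a_k})$ with $a_1>\dots>a_k\ge2$, so that $\mu_i=a_i$. The subvariety $\{x_i=2\text{ for }i\notin I\}$ has generic orbit and index set $I$.

2) A product of $p$ multipliers which differs from $\lambda_p(f)$ is at most $\sqrt{\lambda_{p-1}(f)\lambda_{p+1}(f)}$. These smaller growth rates therefore lie inside the error terms of \cite{DF,Hu}.
\end{remarks}

Our second main result concerns pullbacks and error terms. Products of multipliers are always taken over distinct indices. We write $u_n\approx\lambda^n$ if $C^{-1}n^{-C}\le u_n/\lambda^n\le Cn^C$ for some $C$ and all $n\ge1$.

\begin{theorem}\label{pull}
Assume that $X$ is smooth.

1. Let $H_1,\dots,H_p$ be nef $\mathbb R$-divisors with $\deg(H_1\cdots H_p)>0$. Then there is a product $\lambda$ of $p$ multipliers such that
\[
\deg(f^n)^*(H_1\cdots H_p)\approx\lambda^n.
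\]

2. There are countably many proper closed subsets of $X$ such that, if $V$ lies in none of them, then $\deg_p(f^n,V)\approx(\mu_{i_1}\cdots\mu_{i_p})^n$ for some $i_1<\dots<i_q$ and all $p\le q$.

3. Let $W$ have codimension $p$, and let $W_n$ be its iterated strict pullbacks (Section \ref{sec:pull}). Assume that they are nonzero, and that each proper closed subset contains a component of $W_n$ for only finitely many $n$. Then $(\deg W_n)^{1/n}$ converges to a product of $p$ multipliers.

If the multipliers are distinct, the polynomial factors in 1 and 2 can be replaced by constants.
\end{theorem}

The same method applies to heights. Their growth along the orbit of a subvariety was considered in \cite{DGHLS}. Song \cite{Song} bounded the rate by $\max\{\lambda_q(f),\lambda_{q+1}(f)\}$, and showed that the equality conjectured there can fail.

\begin{theorem}\label{height}
Let $X$ be normal, and let $X$, $f$ and $V$ be defined over a number field. Assume that $V$ has dimension $q$ and generic orbit. Let $h$ be the height of cycles, normalized as in Section \ref{sec:height}. Then $h(f^n_*V)^{1/n}$ converges to a product of $q$ or $q+1$ multipliers.
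\end{theorem}

\begin{remark}
One would like Theorem \ref{main} for all Zariski dense orbits. In Section \ref{sec:last} we show that this is false in positive characteristic, and we prove a substitute which always holds. In characteristic zero it would follow from the dynamical Mordell--Lang conjecture, and we do not prove it unconditionally. We also do not obtain a polynomial error term for all generic orbits.
\end{remark}

\section{Preliminaries on nef divisors}

Until Section \ref{sec:height} the ground field is algebraically closed of arbitrary characteristic. Pullbacks of divisors by morphisms are omitted from the notation. The use of Siu's inequality for dynamical degrees follows Dang \cite{Dang}.

\subsection{Siu's inequality on linear sections}

Siu's theorem \cite[Theorem 2.2.15]{Laz} says that if $A,B$ are nef $\mathbb Q$-divisors on a projective variety of dimension $e$ and $A^e>eA^{e-1}B$, then $A-B$ is big. It holds over any field. We need a version on linear sections whose exceptional set does not depend on the section.

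\begin{lemma}\label{siu}
Let $Y$ be a projective variety of dimension $r+e$, with $e\ge1$. Let $H=H_1\cdots H_r$ be a product of base point free Cartier divisors. Let $A,B$ be nonnegative real combinations of nef Cartier divisors with
\[
A^e\cdot H>e\,A^{e-1}\cdot B\cdot H.
\]
Then there is a proper closed subset $Z\subset Y$ with the following property. If $W\to Y$ is a morphism of projective varieties with image not in $Z$, and $N$ is a product of $\dim W-r-1$ nef $\mathbb R$-divisors on $W$, then $(A-B)\cdot H\cdot N\ge0$ on $W$.
\end{lemma}

\begin{proof}
Decreasing the coefficients of $A$ and increasing those of $B$ slightly, we may assume that they are rational. Put $P=\prod_i|H_i|$, and let $Y'\subset Y\times P$ be the incidence scheme. It is a fibre product of projective bundles over $Y$, so it is integral and flat over $Y$. Its generic fibre over $P$ is a variety of dimension $e$, on which intersection numbers are those of $Y$ multiplied by $H$. By Siu's theorem, a multiple of $A-B$ has a nonzero section $s$ on this fibre.

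Let $G\subsetneq Y'$ be the closure of the zero set of $s$. Let $Z$ be the complement of the image of $Y'\setminus G$ in $Y$. It is a proper closed subset, by flatness.

If the image of $W$ is not in $Z$, then the variety $W'=W\times_YY'$ is not mapped into $G$. The generic fibre of $W'\to P$ represents $H$ on $W$. It is either empty, or a variety on which $s$ is nonzero. In both cases $(A-B)\cdot N$ has nonnegative degree on it.
\end{proof}

\subsection{Mixed degrees}

Let $X_T\subset X^{T+1}$ be the closure of the set of points $(x,f(x),\dots,f^T(x))$. Let $L_n$ be the pullback of $L$ by the $n$-th projection, $0\le n\le T$. Let $\widetilde V\subset X_T$ be the lift of $V$. For $T$ large put
\[
\Psi_V(n_1,\dots,n_q)=L_{n_1}\cdots L_{n_q}\cdot\widetilde V.
\]
This is positive, since each $L_n$ is nef and big on $\widetilde V$. We write $n^{[j]}$ for the entry $n$ repeated $j$ times. Then $\deg_p(f^n,V)=\Psi_V(n^{[p]},0^{[q-p]})$, and the projection formula gives
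\begin{equation}\label{eq:shift}
\Psi_V(n+n_1,\dots,n+n_q)=\deg(f^n|_V)\,\Psi_{V_n}(n_1,\dots,n_q).
\end{equation}

An \emph{array of length} $q\le k$ is a positive symmetric function $\Psi$ on $\mathbb Z_{\ge0}^q$ such that
\begin{equation}\tag{A}
\Psi(H,y^{[e]})\,\Psi(H,x,N)\le k\,\Psi(H,x,y^{[e-1]})\,\Psi(H,y,N)
\end{equation}
for all $x,y$, all $1\le e\le q$, and all tuples $H,N$ of lengths $q-e$ and $e-1$.

The function $\Psi_V$ is an array. To see this, apply Lemma \ref{siu} with $W=Y=\widetilde V$, $A=L_y$ and $B=tL_x$, and let $t$ increase to $\Psi_V(H,y^{[e]})/(e\,\Psi_V(H,x,y^{[e-1]}))$. It also satisfies
\begin{equation}\label{eq:step}
\Psi(n+1,N)\le C\,\Psi(n,N)
\end{equation}
for all $n$ and $N$. Indeed, there is $C$ such that $f$ is given near any point of its domain by forms of degree at most $C$ which do not all vanish there. Hence $CL_n-L_{n+1}$ has a nonzero section on $\widetilde V$.

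For an array $\Psi$, times $a<b$ and $1\le j\le q$, define
\[
R_j(a,b)=\frac{\Psi(b^{[j]},a^{[q-j]})}{\Psi(b^{[j-1]},a^{[q-j+1]})}.
\]
The product of these $q$ ratios is $\Psi(b^{[q]})/\Psi(a^{[q]})$. For $a<b<c$, two special cases of (A) with $y=b$ are
\begin{align}
\Psi(c^{[j]},N)&\le k\,R_j(b,c)\,\Psi(c^{[j-1]},b,N),\label{eq:up}\\
\Psi(a^{[q-j+1]},N)&\le k\,R_j(a,b)^{-1}\,\Psi(a^{[q-j]},b,N).\label{eq:down}
\end{align}

Put $\Phi=\Psi_X$. Let $\theta(n)$ be the maximum of $\big(\deg_p(f^m,X)/\lambda_p(f)^m\big)^{\pm1}$ over $0\le m\le n$ and $0\le p\le k$. By (\ref{eq:lambda}), $\log\theta(n)=o(n)$. The next lemma is a quantitative case of Xie's computation of mixed degrees \cite{Xie}.

\begin{lemma}\label{three}
Let $a<b<c$ and $(n_1,\dots,n_k)=(c^{[i]},b^{[j]},a^{[l]})$. Then $\Phi(n_1,\dots,n_k)$ lies within a factor $C\theta(c-a)^C$ of $\prod_u\mu_u^{n_u}$, where $C$ depends only on $k$.
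\end{lemma}

\begin{proof}
By (\ref{eq:shift}), $\Phi(c^{[i]},a^{[k-i]})=\lambda_k(f)^a\deg_i(f^{c-a},X)$. This proves the lemma for tuples with at most two values. In particular $R_u(a,b)$ and $R_u(b,c)$ lie within a factor $\theta(c-a)^2$ of $\mu_u^{b-a}$ and $\mu_u^{c-b}$. Iterating (\ref{eq:up}) and (\ref{eq:down}) gives
\begin{align*}
\Phi(c^{[i]},b^{[j]},a^{[l]})&\le k^k\,\Phi(b^{[k]})\prod_{u\le i}R_u(b,c)\prod_{u>i+j}R_u(a,b)^{-1},\\
\Phi(c^{[i+j]},a^{[l]})&\le k^k\,\Phi(c^{[i]},b^{[j]},a^{[l]})\prod_{i<u\le i+j}R_u(b,c).
\end{align*}
The first line gives the upper bound and the second gives the lower bound.
\end{proof}

\section{Dynamical degrees of subvarieties}

We first prove the recursive inequalities. We then derive their consequences for abstract arrays, and finally prove Theorems \ref{main} and \ref{uniform}.

\subsection{Recursive inequalities}

Put $\mu_0^{-1}=\mu_{k+1}=0$. We say that an array of length $q$ satisfies (B) \emph{at $a<b<c$ with constant $\eta\ge1$} if
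\begin{equation}\tag{B}
\Psi(b^{[r+1]},N)\le\eta\Big(\mu_w^{-(c-b)}\,\Psi(c,b^{[r]},N)+\mu_{w+r+1}^{\,b-a}\,\Psi(a,b^{[r]},N)\Big)
\end{equation}
for all $0\le r<q$, all $0\le w\le k-r$, and all tuples $N$ of length $q-r-1$. For $r=0$ these are inequalities of the type found in \cite{Xie}. The cases $r>0$ will force the indices in Theorem \ref{main} to be distinct.

\begin{lemma}\label{key}
There is a function $\eta(n)=C\theta(n)^C$ with the following property. For $a<b<c$ there is a proper closed subset $Z\subset X$, depending only on $b-a$ and $c-a$, such that $\Psi_V$ satisfies {\rm(B)} at $(a,b,c)$ with constant $\eta(c-a)$ whenever $V_a\not\subset Z$. Moreover $N$ may be replaced by any product of nef $\mathbb R$-divisors on $\widetilde V$.
\end{lemma}

\begin{proof}
Assume first that $a=0$. Fix $r$ and $w$, and put
\[
e=k-r,\qquad s=\mu_w^{-(c-b)},\qquad t=\mu_{w+r+1}^{\,b-a},\qquad A=sL_c+tL_a.
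\]
The numbers $s,t$ are not both zero. Let $i+l=e-1$. Write $\gtrsim$ for an inequality up to a factor $C\theta(c-a)^C$. If $i<w$, Lemma \ref{three} gives
\[
\frac{s\,\Phi(c^{[i+1]},b^{[r]},a^{[l]})}{\Phi(c^{[i]},b^{[r+1]},a^{[l]})}\gtrsim\Big(\frac{\mu_{i+1}}{\mu_w}\Big)^{c-b}\ge1.
\]
If $i\ge w$, it gives
\[
\frac{t\,\Phi(c^{[i]},b^{[r]},a^{[l+1]})}{\Phi(c^{[i]},b^{[r+1]},a^{[l]})}\gtrsim\Big(\frac{\mu_{w+r+1}}{\mu_{i+r+1}}\Big)^{b-a}\ge1.
\]
In both cases $A\cdot L_c^iL_a^lL_b^r\gtrsim L_c^iL_a^lL_b^{r+1}$. Expanding $A^{e-1}$ we obtain, for a suitable $C$,
\[
\eta(c-a)\,A^e\cdot L_b^r>e\,A^{e-1}\cdot L_b^{r+1}.
\]
Apply Lemma \ref{siu} on $X_{c-a}$ with $H=L_b^r$ and $B=L_b/\eta(c-a)$. Let $Z$ be the union, over $r$ and $w$, of the images of the resulting closed sets under the projection to the factor of index $0$. This projection is birational, so $Z\ne X$.

For any $a$, the conclusion now follows from Lemma \ref{siu}, applied to the morphism $\widetilde V\to X_{c-a}$ given by the factors of indices $a,\dots,c$.
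\end{proof}

\subsection{Interlacing}

In this subsection $\mu_1\ge\dots\ge\mu_k$ may be any list of positive numbers.

\begin{lemma}\label{inter}
Let $\Psi$ be an array of length $q$ satisfying {\rm(B)} at $(a,b,c)$ with constant $\eta$. Put $E=2k\eta$. Then there are $1\le i_1<\dots<i_q\le k$ such that, for all $j$,
\[
R_j(a,b)\le E\,\mu_{i_j}^{\,b-a}\qquad\text{and}\qquad\mu_{i_j}^{\,c-b}\le E\,R_j(b,c).
\]
\end{lemma}

\begin{proof}
Let $j\le l\le q$ and $r=l-j$. Apply (B) with $N=(c^{[j-1]},a^{[q-l]})$, and bound its right side by (\ref{eq:up}) and (\ref{eq:down}). After division by the left side we get
\[
1\le k\eta\Big(\mu_w^{-(c-b)}R_j(b,c)+\mu_{w+r+1}^{\,b-a}R_l(a,b)^{-1}\Big).
\]
So for each $0\le w\le k-r$,
\begin{equation}\label{eq:alt}
\mu_w^{\,c-b}\le E\,R_j(b,c)\qquad\text{or}\qquad R_l(a,b)\le E\,\mu_{w+l-j+1}^{\,b-a}.
\end{equation}
The first alternative is impossible for $w=0$, and the second for $w=k-r$.

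Let $u_j\ge1$ be the least $w$ for which the first alternative holds. Taking $l=q$ and $w=k-q+j$ shows that $u_j$ exists and that $u_j\le k-q+j$. Put
\[
i_l=\max_{j\le l}\,(u_j+l-j).
\]
These indices increase strictly and lie in $[1,k]$. Since $i_l\ge u_l$, we have $\mu_{i_l}^{\,c-b}\le ER_l(b,c)$. Finally choose $j$ attaining the maximum, and use (\ref{eq:alt}) with $w=u_j-1$. The first alternative fails, so $R_l(a,b)\le E\mu_{i_l}^{\,b-a}$.
\end{proof}

\begin{proposition}\label{growth}
Let $\Psi$ be an array of length $q$ satisfying {\rm(\ref{eq:step})} for large $n$. Let $m\ge1$, and suppose that {\rm(B)} holds at $(tm,(t+1)m,(t+2)m)$ with constant $\eta$ for all large $t$. Put $E=2k\eta$, and assume that
\begin{equation}\label{eq:gap}
E^2<(\mu_i/\mu_{i'})^m\qquad\text{whenever }\mu_i>\mu_{i'}.
\end{equation}
Then there are $i_1<\dots<i_q$ such that, for each $p\le q$, all limit points of $\Psi(n^{[p]},0^{[q-p]})^{1/n}$ lie within a factor $(kE)^{p/m}$ of $\mu_{i_1}\cdots\mu_{i_p}$.
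\end{proposition}

\begin{proof}
Put $\rho_j(t)=R_j(tm,(t+1)m)$. For large $t$, Lemma \ref{inter} gives numbers $\nu_j(t)=\mu_{i_j(t)}$ with
\begin{equation}\label{eq:chain}
\rho_j(t)\le E\,\nu_j(t)^m,\qquad\nu_j(t)^m\le E\,\rho_j(t+1).
\end{equation}
Thus $\nu_j(t)^m\le E^2\nu_j(t+1)^m$, and (\ref{eq:gap}) forces $\nu_j(t)\le\nu_j(t+1)$. So $\nu_j(t)$ is eventually a constant $\nu_j=\mu_{i_j}$, where $i_1<\dots<i_q$. Choose $t_0$ such that, for $t\ge t_0$, (B) holds and
\[
E^{-1}\nu_j^m\le\rho_j(t)\le E\,\nu_j^m.
\]

Fix $p\ge1$ and put $d_n=\Psi(n^{[p]},0^{[q-p]})$. By (\ref{eq:step}) it suffices to bound $d_n$ for $n$ divisible by $m$. Iterating (\ref{eq:up}) gives
\[
d_{(t+1)m}\le k^p\rho_1(t)\cdots\rho_p(t)\,d_{tm},
\]
which proves the upper bound.

For the lower bound, freeze $q-p$ entries and put $\Psi'(N)=\Psi(N,(t_0m)^{[q-p]})$. This function of $p$ entries inherits (A) and (B). So (\ref{eq:chain}) holds for its ratios $\rho'_j(t)$ and some nondecreasing multipliers $\nu'_j(t)$, for $t\ge t_0$. By definition $\rho'_j(t_0)=\rho_j(t_0)$ for $j\le p$. Hence $\nu_j^m\le E^2\nu'_j(t_0)^m$, and (\ref{eq:gap}) gives $\nu'_j(t)\ge\nu_j$ for all $t\ge t_0$. Therefore, for $t>t_0$,
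\[
\frac{\Psi'(((t+1)m)^{[p]})}{\Psi'((tm)^{[p]})}=\prod_{j\le p}\rho'_j(t)\ge E^{-p}(\nu_1\cdots\nu_p)^m.
\]
By (\ref{eq:up}) with $j=1$, $\Psi'(n^{[p]})$ is at most a constant times $d_n$. The lower bound follows.
\end{proof}

Suppose that the hypotheses hold for all large $m$, with constants $\eta=e^{o(m)}$. Then (\ref{eq:gap}) is automatic for large $m$, and one set of indices occurs for infinitely many $m$. Letting $m\to\infty$ we get
\begin{equation}\label{eq:limit}
\lim_{n\to\infty}\Psi(n^{[p]},0^{[q-p]})^{1/n}=\mu_{i_1}\cdots\mu_{i_p},\qquad0\le p\le q.
\end{equation}

\subsection{Proofs of Theorems \ref{main} and \ref{uniform}}

Let $Z_m$ be the closed set given by Lemma \ref{key} for $(0,m,2m)$. The corresponding constant is $\eta(2m)=e^{o(m)}$. Theorem \ref{uniform} is Proposition \ref{growth} for $\Psi_V$, with $Z=Z_m$ and $m$ large.

If the orbit is generic, then for every $m$ we have $V_n\not\subset Z_m$ for large $n$. So (\ref{eq:limit}) holds, which proves parts 1 and 3 of Theorem \ref{main}.

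By (\ref{eq:up}) with $j=1$ and (\ref{eq:down}) with $j=q$, replacing an entry $0$ by a fixed $n_0$ changes $\Psi_V$ by a bounded factor. With (\ref{eq:shift}) this gives $\lambda_p(f,V_{n_0})=\lambda_p(f,V)$. Now let $X\dashrightarrow X'$ be birational, and let $L'$ be a hyperplane class on $X'$. After replacing $V$ by some $V_{n_0}$, this map is a local isomorphism at the generic point of every $V_n$. As in the proof of (\ref{eq:step}), the divisors $CL_n-L'_n$ and $CL'_n-L_n$ have nonzero sections on a common lift of $V$, with $C$ independent of $n$. So the degrees computed on $X$ and on $X'$ differ by a bounded factor. This proves part 2.

Part 4 holds because any norm on $N^{k-q}_{\mathbb R}(X)$ is comparable to the degree on effective classes \cite[Section 2.4]{T1}. \qed

\section{Pullbacks and error terms}\label{sec:pull}

When (B) holds at all triples, the error term for $\Psi$ is controlled by the error term for $X$.

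\begin{proposition}\label{error}
Let $\Psi$ be an array satisfying {\rm(B)} at every $a<b<c$ with constant $\eta(c-a)$, where $\eta$ is nondecreasing and $\log\eta(n)=o(n)$. Then {\rm(\ref{eq:limit})} holds, and there are $C,T$ such that $\Psi(n^{[p]},0^{[q-p]})$ lies within a factor $C\eta(Tn)^C$ of $(\mu_{i_1}\cdots\mu_{i_p})^n$.
\end{proposition}

\begin{proof}
Inequality (\ref{eq:step}) is (B) at $(n,n+1,n+2)$ with $r=w=0$. So (\ref{eq:limit}) holds, and $R_j(0,n)=\nu_j^ne^{o(n)}$ with $\nu_j=\mu_{i_j}$. By (\ref{eq:up}) and (\ref{eq:down}), replacing an entry $0$ by $b\ge1$ changes $\Psi$ by a factor $e^{O(b)}$. Hence, uniformly in $c>b$,
\begin{equation}\label{eq:lip}
R_j(b,c)=R_j(0,c)\,e^{O(b)}.
\end{equation}
It suffices to estimate each $R_j(0,n)$ for large $n$. Fix a large integer $T$.

Apply Lemma \ref{inter} at $(0,n,Tn)$, and let $\nu$ be the $j$-th multiplier that it gives. For large $n$, (\ref{eq:lip}) yields $\nu^{(T-1)n}\le\nu_j^{(T-1)n}e^{C'n}$, with $C'$ independent of $T$. There are finitely many multipliers and $T$ is large, so $\nu\le\nu_j$. Therefore $R_j(0,n)\le2k\eta(Tn)\,\nu_j^n$.

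Next put $E=2k\eta(n)$ and $b=\lceil T\log E\rceil$, so that $b<n$ for large $n$. Apply Lemma \ref{inter} at $(0,b,n)$. The $j$-th multiplier $\nu$ now satisfies $\nu\ge e^{-1/T}R_j(0,b)^{1/b}$. Since $T$ and $b$ are large, $\nu\ge\nu_j$. Thus $R_j(b,n)\ge\nu_j^{n-b}/E$, and (\ref{eq:lip}) gives $R_j(0,n)\ge\nu_j^nE^{-C}$.
\end{proof}

We use the following results of Hu \cite{Hu}, valid for normal $X$ in any characteristic. One has $\deg_p(f^n,X)\le Cn^{2p(k-p)}\lambda_p(f)^n$, and $\deg_p(f^n,X)/\lambda_p(f)^n$ has a positive limit if $\mu_p>\mu_{p+1}$. Submultiplicativity gives $\deg_p(f^n,X)\ge C^{-1}\lambda_p(f)^n$. So $\theta$ and $\eta$ grow at most polynomially, and they are bounded if the multipliers are distinct.

To define strict pullbacks, fix dense open sets $U',U\subset X$ such that $f:U'\to U$ is finite and flat. Put $W_0=W$, and let the cycle $W_{n+1}$ be the closure of the flat pullback of $W_n|_U$.

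\begin{proof}[Proof of Theorem \ref{pull}]
For part 2, take the closures of the preimages, under all iterates of $f$, of all the closed sets in Lemma \ref{key}. If $V$ lies in none of them, Proposition \ref{error} applies to $\Psi_V$.

In parts 1 and 3 put $q=k-p$. The case $q=0$ is clear, so let $q\ge1$.

For part 1 we reverse time. Let $\alpha_T$ be the pullback of $H_1\cdots H_p$ to $X_T$ by the last projection, and put
\[
\Psi(n_1,\dots,n_q)=\lambda_k(f)^{-T}\,\alpha_T\cdot L_{T-n_1}\cdots L_{T-n_q}.
\]
This does not depend on $T\ge\max n_j$. It is positive, because $\Psi(0^{[q]})=\deg(H_1\cdots H_p)>0$ and all $L_n$ are nef and big. It satisfies (A): approximate the factors of $\alpha_T$ by ample $\mathbb Q$-divisors, and include very ample multiples of these in the product $H$ of Lemma \ref{siu}.

Now apply Lemma \ref{key} to $V=X$ at $(T-c,T-b,T-a)$, with $\alpha_T$ included in $N$ and with $k-r-w$ in place of $w$. It shows that $\Psi$ satisfies (B) at every triple for the list $\mu'_i=1/\mu_{k+1-i}$. We have
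\[
\deg(f^n)^*(H_1\cdots H_p)=(\mu_1\cdots\mu_k)^n\,\Psi(n^{[q]}).
\]
So Proposition \ref{error} gives part 1. It also gives the last assertion of the theorem.

For part 3 put $d_n=\lambda_k(f)^{-n}\deg W_n$. Let $\kappa_1\ge\kappa_2\ge\cdots$ be the inverses of the products of $q$ multipliers. Fix $m$, put $E=2k\eta(2m)$, and let $n$ be large. Then $f_*W_{n+1}=\lambda_k(f)W_n$, and no component $Y$ of $W_{n+2m}$ lies in $Z_m$. Lemma \ref{inter} at $(0,m,2m)$ involves only these three times, so it applies to $\Psi_Y$. Multiplying its inequalities, we find $\kappa$ in our list with
\[
\Psi_Y(m^{[q]})\le E^q\min\big\{\kappa^{-m}\Psi_Y(0^{[q]}),\ \kappa^m\Psi_Y((2m)^{[q]})\big\}.
\]
For each $w$, either $\kappa\ge\kappa_w$ or $\kappa\le\kappa_{w+1}$. Summing over $Y$ with multiplicities gives
\[
d_{n+m}\le E^q\big(\kappa_w^{-m}d_{n+2m}+\kappa_{w+1}^m\,d_n\big).
\]
This is (B) for the array $(d_n)$ of length one and the list $(\kappa_w)$. The case $m=1$, $w=0$ is (\ref{eq:step}). By (\ref{eq:limit}), $d_n^{1/n}$ tends to some $\kappa_w$, and $\lambda_k(f)\kappa_w$ is a product of $p$ multipliers.
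\end{proof}

\section{Zariski dense orbits and heights}

\subsection{Zariski dense orbits}

The following consequence of Theorem \ref{uniform} extends to every dimension a theorem of Matsuzawa and Wang \cite{MW} on cohomologically hyperbolic birational maps of threefolds.

\begin{corollary}
Let $f$ be birational and $k\ge2$. Assume that no product of $q$ multipliers, with $0<q<k$, equals $1$. Then there is a dense open set $U\subset X$ such that every infinite orbit of a point which stays in $U$ is Zariski dense. If $K=\overline{\mathbb Q}$, then $f$ has a Zariski dense orbit in $X(\overline{\mathbb Q})$.
\end{corollary}

\begin{proof}
Choose $\varepsilon$ so that none of these products is within a factor $1+\varepsilon$ of $1$. Take $Z$ as in Theorem \ref{uniform}, and enlarge it so that $f$ is an open immersion on $U=X\setminus Z$. Let $V$ be a component of maximal dimension $q>0$ of the closure of an infinite orbit in $U$. Every such component meets $U$, and $f$ maps it birationally onto another one. So $V_n\not\subset Z$ for all $n$, and $\deg_q(f^n,V)$ is bounded. Theorem \ref{uniform} forces $q=k$.

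Amerik \cite{Am} proved that a dominant rational selfmap of infinite order of a variety over $\overline{\mathbb Q}$ has a $\overline{\mathbb Q}$-point with well-defined infinite orbit. Since $\mu_1\ne1$, this applies to $f:U\dashrightarrow U$.
\end{proof}

\subsection{Heights of subvarieties}\label{sec:height}

Let $X\subset\mathbb P^M$, $f$ and $V$ be defined over a number field. We may assume that each homogeneous coordinate of the embedding is repeated three times. Let $\overline L$ be $\mathcal O(1)$ over the ring of integers, with the Mahler metric
\[
\|s\|(x)=|s(x)|/\mathfrak m(x),\qquad\log\mathfrak m(x)=\int_{(S^1)^{M+1}}\log\Big|\sum_ju_jx_j\Big|\,du.
\]
This metric is continuous and semipositive. On $X$, subharmonicity gives $\mathfrak m(x)\ge\mathfrak m(1,1,1)\max|x_j|$, and $\mathfrak m(1,1,1)>1$. So on $X$ the bundle $\overline L$ is the sum of a nef hermitian line bundle and a positive constant.

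Taking closures over the ring of integers, put
\[
\widehat\Psi_V(n_0,\dots,n_q)=\overline L_{n_0}\cdots\overline L_{n_q}\cdot\widetilde V,\qquad h(f^n_*V)=\widehat\Psi_V(n^{[q+1]}).
\]
Each value of $\widehat\Psi_V$ is at least a fixed positive multiple of every value of $\Psi_V$ obtained by omitting one entry. Hence $\widehat\Psi_V$ is positive, and it changes by a bounded factor if we use a smooth arithmetically ample metric instead.

The passage to the parameter space in the next proof is modelled on Moriwaki's heights \cite{Mor}.

\begin{lemma}\label{arith}
Lemma \ref{siu} holds for projective arithmetic varieties and nef hermitian line bundles, with absolute dimensions, if each $H_i$ is the pullback of $\overline L$ by a morphism to $\mathbb P^M$.
\end{lemma}

\begin{proof}
Let $P$ be the product of $r$ dual projective spaces. Let $\xi_i$ be $\mathcal O(1)$ on the $i$-th factor, with the metric $|s(u)|/\max|u_j|$. It is nef, $\xi_i^{M+1}=0$, and $c_1(\xi_i)^M$ is the Haar measure of the compact torus.

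For $W\to Y$ let $W'\subset W\times P$ be the incidence scheme. If $r=1$, it is the divisor of the section $\sum u_jx_j$ of $H_1+\xi_1$. By the choice of the metric, the logarithm of the norm of this section has mean zero on the torus for every $x$. The formula for intersection with the divisor of a section, and induction on $r$, now give two facts. First, an intersection number on $W'$ of the $\xi_i$ and of classes from $W$ vanishes if some $\xi_i$ occurs more than $M$ times. Second, for a product $N$ of classes from $W$,
\[
N\cdot\xi_1^M\cdots\xi_r^M\cdot W'=N\cdot H\cdot W.
\]

Put $\xi=\sum\xi_i$ and $d=\dim Y'=e+rM$. On $Y'$, as $T\to\infty$,
\[
(A+T\xi)^d-d\,(A+T\xi)^{d-1}B=c\,T^{rM}\big(A^eH-eA^{e-1}BH+o(1)\big)
\]
with $c>0$. Yuan's inequality \cite{Yuan} says that $\widehat{\mathrm{vol}}(A'-B)\ge A'^d-dA'^{d-1}B$ for nef $A',B$. So for large $T$ a multiple of $A+T\xi-B$ has a nonzero section of norm at most $1$. Define $Z$ from its zero set as in Lemma \ref{siu}. If $W$ is not mapped into $Z$, then
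\[
0\le(A+T\xi-B)\cdot N\cdot\xi_1^M\cdots\xi_r^M\cdot W'=(A-B)\cdot H\cdot N\cdot W.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
Song \cite{Song} proved that, for $0\le p\le k+1$,
\[
\lim_{n\to\infty}\widehat\Psi_X(n^{[p]},0^{[k+1-p]})^{1/n}=\max\{\lambda_p(f),\lambda_{p-1}(f)\},
\]
where $\lambda_{-1}=\lambda_{k+1}=0$. The successive ratios of these limits are the numbers $\mu_1,\dots,\mu_k,1$ in decreasing order. Formula (\ref{eq:shift}) also holds for $\widehat\Psi$.

The proofs of (A) and of Lemmas \ref{three} and \ref{key} used only Lemma \ref{siu}, formula (\ref{eq:shift}) and the limits for $X$. By Lemma \ref{arith} they apply to $\widehat\Psi_V$, with $k+1$, $q+1$ and this longer list. For large $n$, (\ref{eq:step}) follows from (B) at $(n,n+1,n+2)$. By (\ref{eq:limit}), $h(f^n_*V)^{1/n}$ tends to a product of $q+1$ entries of the list.
\end{proof}

\section{Non-generic orbits and positive characteristic}\label{sec:last}

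We return to an algebraically closed field. The \emph{return set} of $V$ to a closed set $Z$ is $\{n:V_n\subset Z\}$.

\subsection{Existence of the limits without genericity}

\begin{proposition}
Assume that every return set of $V$ is the union of a finite set and finitely many arithmetic progressions. Then all the limits $\lambda_p(f,V)$ exist. If the orbit is Zariski dense, it is generic.
\end{proposition}

\begin{proof}
Let $Y$ be minimal among the closed sets with infinite return set. It is irreducible, and contains $V_{a+sn}$ for some $a\ge0$, $s\ge1$ and all $n$. By minimality $f^s$ induces a dominant selfmap of $Y$, for which $V_a$ has generic orbit. Theorem \ref{main} gives the limits along this progression, and (\ref{eq:step}) extends them to all $n$. If $Y\ne X$, the orbit lies in the closures of finitely many preimages of $Y$, so it is not dense.
\end{proof}

The hypothesis clearly holds for hypersurfaces. In characteristic zero it is the dynamical Mordell--Lang conjecture for the generic point of $V$. Bell, Ghioca and Tucker \cite{BGT} proved this conjecture for \'etale endomorphisms of quasi-projective varieties. So for these maps, which include polynomial automorphisms, the limits exist for every subvariety.

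\subsection{A counterexample}

Let $K$ have characteristic $\ell>0$, and let $t\in K$ be transcendental over $\mathbb F_\ell$. On $\mathbb A^4\subset\mathbb P^4$ consider
\[
f(x,y,s,z)=\big(tx,\ (1-t)y,\ s,\ (x+y-1)z^2+s\big),\qquad V=\{x=y=1,\ z=s\}.
\]
By the product formula \cite{T2,Dang}, the multipliers are $2,1,1,1$. The curve $V_n$ is given by $x=t^n$, $y=(1-t)^n$ and $z=P_n(s)$, where
\[
P_0=s,\qquad P_{n+1}=\big(t^n+(1-t)^n-1\big)P_n^2+s.
\]
As in Lech's classical example \cite{Lech}, the coefficient of $P_n^2$ vanishes exactly when $n$ is a power of $\ell$. Therefore
\[
\deg_1(f^n,V)=\deg P_n=2^{\,n-\ell^j-1}\qquad\text{for }\ell^j<n\le\ell^{j+1}.
\]
So $\deg_1(f^n,V)^{1/n}$ has lower limit $1$ and upper limit $2^{1-1/\ell}$. The limit does not exist, and the upper limit is not a multiplier.

The orbit is Zariski dense. Indeed, let a polynomial $F$ vanish on all $V_n$. If $\deg P_n>\deg F$, then $F(t^n,(1-t)^n,s,z)$ is identically zero. This happens on arbitrarily long intervals of values of $n$. The numbers $t^i(1-t)^j$ are distinct, so Vandermonde's determinant gives $F=0$.

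\subsection{Dense orbits in any characteristic}

In the example the largest growth rate over long time intervals is $2$, which is a multiplier. This is a general fact.

\begin{proposition}
Let $V$ have Zariski dense orbit, and put $d_n=\deg_q(f^n,V)$. Then $\lambda=\lim_{T\to\infty}\sup_n(d_{n+T}/d_n)^{1/T}$ is a product of $q$ multipliers.
\end{proposition}

\begin{proof}
The limit exists by (\ref{eq:step}) and Fekete's lemma. By (\ref{eq:step}) it can be computed with $n$ and $T$ divisible by a fixed large $m$. In any characteristic, a return set is a finite union of arithmetic progressions and a set of Banach density zero \cite{BGT2}. For a dense orbit and a proper closed set, no infinite progression occurs. Call $t$ bad if $V_{tm}\subset Z_m$. Then the bad $t$ have Banach density zero.

For the other $t$, put $x_t=\prod_j\nu_j(t)$, with $\nu_j(t)$ as in (\ref{eq:chain}) and $E=2k\eta(2m)$. Then $x_t$ is nondecreasing between bad indices, and
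\[
d_{(t+1)m}/d_{tm}\le E^qx_t^m,\qquad x_t^m\le E^q\,d_{(t+2)m}/d_{(t+1)m}.
\]
Let $x$ be the largest value which $x_t$ takes on arbitrarily long intervals. The second inequality gives $\lambda\ge E^{-q/m}x$. Every $t$ with $x_t>x$ lies within a bounded distance of a bad index, so these $t$ also have Banach density zero. The first inequality and (\ref{eq:step}) now give $\lambda\le E^{q/m}x$. Letting $m\to\infty$ completes the proof.
\end{proof}

\end{document}
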